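\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Pure}{\operatorname{Pure}}
\newcommand{\C}{\mathbb C}
\newcommand{\WW}{\mathbb W}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\p}{\mathfrak p}
\newcommand{\U}{\mathsf U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

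\title[Howe duality for reducible representations]{On even lattices, conductors, and Howe duality for reducible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Howe duality from irreducible to reducible representations, for all irreducible reductive dual pairs over a non-archimedean local field of characteristic not $2$ and of any residue characteristic. Even lattices define a conductor on both members of the pair. On representations that are pure of a given conductor, the theta lift is the duality between right and left modules over a single algebra. For irreducible $\pi$ it follows that $\Theta(\pi)$ has a unique irreducible quotient, that this quotient has the conductor of $\pi$, that their lowest types correspond with equal multiplicities, and that all other constituents of $\Theta(\pi)$ have larger conductor. The proof uses only lattices and the Heisenberg group. It also establishes Takeda's two conjectural lemmas for even self-dual lattices.
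\end{abstract}

\maketitle

\section{\bf Introduction}

Let $F$ be a non-archimedean local field of characteristic not $2$ and residue characteristic $p$. Let $(G,H)$ be the irreducible reductive dual pair attached to spaces $V$ and $W$, and let $(\omega,S)$ be its Weil representation. For an admissible representation $\pi$ of $G$ put
\[
\Theta(\pi)=(S\otimes\pi^\vee)_G,
\]
and define $\Theta(\sigma)$ likewise for a representation $\sigma$ of $H$. Howe duality asserts that if $\pi$ is irreducible and $\Theta(\pi)\ne0$, then $\Theta(\pi)$ has a unique irreducible quotient, and that this quotient determines $\pi$.

For odd $p$ this was proved with lattice models by Howe and Waldspurger (\cite[Ch.~5]{MVW}, \cite{H90}, \cite{Wa}). Takeda \cite{T} began to carry that method over to $p=2$. He reduced the unramified case to two conjectural lemmas. His main theorem gives the unique quotient for an unramified pair $({\rm O}(2n),{\rm Sp}(2n))$ when the conductor of $\pi$ is a deep enough multiple of a self-dual lattice. Howe duality is now known for all $p$, by M\'inguez \cite{Mi} for pairs of type II and by Gan--Takeda \cite{GT} and Gan--Sun \cite{GS} for pairs of type I. Their proofs go through Jacquet modules.

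These theorems concern irreducible representations, and the proofs valid for $p=2$ give no information on compact subgroups. Over $\mathbb R$, Howe's proof \cite{H89} also matches the $K$-types of lowest degree; see \cite{GW} for their multiplicities. In this paper we construct such a matching for every non-archimedean pair, and we use it to prove Howe duality for reducible representations.

We describe the results; precise conventions are given below. For an even lattice $L\subset V$ with dual $L^\vee$, let $d(L)$ be the length of $L^\vee/L$, let $G_L$ be the stabilizer of $L$, and put
\[
J(L)=\{g\in G:(g-1)L^\vee\subseteq L\}.
\]
We fix a good lattice $\Lambda\subset W$ (Definition \ref{D:good}); one always exists, and for symplectic $W$ it is a self-dual lattice. Let $K\subset H$ be its stabilizer. The lattice $L\otimes\Lambda$ lifts canonically to the Heisenberg group, and its fixed vectors form a finite dimensional space $S_L\subset S$. Let $\TT$ be the set of irreducible representations of $K$ that occur in $S$.

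\begin{Thm}\label{T:types}
Let $\tau\in\TT$. The even lattices $L$ that are maximal subject to $\Hom_K(\tau,S_L)\neq0$ form one $G$-orbit. If $L_\tau$ is one of them, then
\[
\rho_\tau:=\Hom_K(\tau,S_{L_\tau})
\]
is irreducible under $G_{L_\tau}$ and generates $\Hom_K(\tau,S)$ under $G$. The conjugacy class of $(L_\tau,\rho_\tau)$ determines $\tau$.
\end{Thm}

Put $\deg\tau=d(L_\tau)$. The \emph{conductors} of smooth representations $\pi$ of $G$ and $\sigma$ of $H$ are
\begin{align*}
c(\pi)&=\min\{d(L):\Hom_{J(L)}(S_L,\pi)\ne0\},\\
c(\sigma)&=\min\{d(L):\Hom_K(S_L,\sigma)\neq0\},
\end{align*}
with $\min\emptyset=\infty$. For $G={\rm O}(V)$ with its usual splitting, $J(L)$ acts trivially on $S_L$. In that case $c(\pi)$ is the least $d(L)$ with $\pi^{J(L)}\neq0$, a numerical form of the conductor used in \cite{T}.

A representation is \emph{pure of conductor $d$} if all its non-zero subrepresentations and quotients have conductor $d$. Let $\Pure_d(G)$ be the category of smooth representations that are pure of conductor $d$ and are quotients of a direct sum of copies of $S$. Define $\Pure_d(H)$ in the same way. Every irreducible admissible $\pi$ with $\Theta(\pi)\ne0$ lies in $\Pure_{c(\pi)}(G)$.

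\begin{Thm}[Main Theorem]\label{T:main}
For each $d\geq0$ there is a unital $\C$-algebra $R_d$ (possibly zero) with the following properties.
\begin{enumerate}
\item The functors
\[
\pi\mapsto\pi^\flat=\bigoplus_{\deg\tau=d}\Hom_{G_{L_\tau}}(\rho_\tau,\pi),
\qquad
\sigma\mapsto\sigma^\flat=\bigoplus_{\deg\tau=d}\Hom_K(\tau,\sigma)
\]
are equivalences from $\Pure_d(G)$ to the category of right $R_d$-modules, and from $\Pure_d(H)$ to the category of left $R_d$-modules.
\item Let $\pi\in\Pure_d(G)$ be admissible, and let $\theta(\pi)$ be the quotient of $\Theta(\pi)$ by its largest subrepresentation of conductor $>d$. Then $\theta(\pi)$ is an admissible object of $\Pure_d(H)$, and $\theta(\pi)^\flat$ is naturally the dual module of $\pi^\flat$. The same holds with $G$ and $H$ exchanged.
\end{enumerate}
Hence $\theta$ is an anti-equivalence between the admissible objects of $\Pure_d(G)$ and of $\Pure_d(H)$, and $\theta\circ\theta\cong{\rm id}$.
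\end{Thm}

Thus $\theta$ matches morphisms, endomorphism rings and non-split extensions in these categories, whatever the sizes of $V$ and $W$. For simple modules we obtain the following.

\begin{Thm}\label{T:irred}
Let $\pi$ be an irreducible admissible representation of $G$ with $\Theta(\pi)\neq0$, and let $d=c(\pi)$.
\begin{enumerate}
\item $\Theta(\pi)$ has a unique irreducible quotient $\theta(\pi)$. It has conductor $d$, and the kernel of $\Theta(\pi)\to\theta(\pi)$ has conductor $>d$.
\item For all $\tau\in\TT$,
\[
\dim\Hom_K(\tau,\theta(\pi))\le\dim\Hom_K(\tau,\Theta(\pi))\le\dim\Hom_{G_{L_\tau}}(\rho_\tau,\pi).
\]
If $\deg\tau=d$, both inequalities are equalities. For some $\tau$ of degree $d$ the common value is not zero.
\item Statement (1) also holds with $G$ and $H$ exchanged, and $\theta(\theta(\pi))\cong\pi$.
\end{enumerate}
\end{Thm}

This contains the main theorem of \cite{T} and the duality theorems of \cite{Mi,GT,GS}, none of which is used in the proof. The kernel in (1) can be non-zero: the trivial representation of the split ${\rm O}(4)$ lifts to a reducible principal series of ${\rm SL}_2$.

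The two key lemmas behind these theorems also prove both conjectural lemmas of \cite{T} when the self-dual lattices are even (Theorem \ref{T:unram}). We do not treat those conjectures for lattices that are not even, and we do not compute $R_d$. In particular we give no new criterion for $\Theta(\pi)\neq0$.

Several ideas come from earlier work. The use of one vector that is cyclic for two Hecke algebras is Howe's \cite{H89}. For odd $p$, generation theorems and cyclic vectors of the kind used here occur in the proofs in \cite{MVW,H90,Wa}. Separating orbits by Witt's theorem goes back to Howe's treatment of spherical vectors \cite{H79}, and the gluing of lattices is as in Nikulin \cite{N}. Over finite fields, invariants and commutants were described through self-dual codes in \cite{NRS,GNW}; see also \cite{MG}. For tempered representations in equal rank, a $C^*$-algebraic Morita equivalence is given in \cite{MS}. As far as we know, Theorem \ref{T:main} has not appeared for any $p$, and neither have Theorem \ref{T:types} and the refinements in Theorem \ref{T:irred} for $p=2$.

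Sections 2 and 3 contain what we need on the Heisenberg group and on lattices. The key lemmas are stated in Section 4 and proved in Sections 5 and 6. Section 7 proves the three theorems above, and Section 8 returns to unramified pairs.

\medskip
\begin{center}{\bf Notations}\end{center}

Fix a non-trivial additive character $\psi$ of $F$. Let $(D,a\mapsto\bar a)$ be one of the following algebras with involution: $F$; a quadratic extension $E$; the quaternion division algebra; or $D_0\times D_0^{\rm op}$ with the exchange involution, where $D_0$ is a central division algebra. Let $\OO$ be its maximal order and $\tr:D\to F$ the reduced trace.

Let $V\neq0$ be a free right $D$-module of rank $m$ with a non-degenerate $\epsilon$-Hermitian form, and $W\neq0$ a free left $D$-module of finite rank with a non-degenerate $(-\epsilon)$-Hermitian form. Our conventions are $(xa,yb)=\bar a(x,y)b$ on $V$ and $(a\lambda,b\mu)=a(\lambda,\mu)\bar b$ on $W$. Then $\WW=V\otimes_DW$ is symplectic for
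\[
\la x\otimes\lambda,y\otimes\mu\ra=\tr\big((x,y)\overline{(\lambda,\mu)}\big).
\]
Up to restriction of scalars this gives all irreducible dual pairs \cite[Ch.~1]{MVW}. The groups $G$ and $H$ are the inverse images of the two isometry groups in the metaplectic double cover; they commute \cite[Ch.~2, II.5]{MVW}. Subgroups defined by their action on $V$ or $W$ are also taken in the cover. Representations are complex, smooth and genuine. We write $X[\rho]$ for an isotypic component, and $G\cdot X$ for the span of the $G$-translates of $X$.

Fix invertible two-sided ideals $I_V,I_W$ of $\OO$, stable under the involution, with
\[
I_VI_W=\{a\in D:\psi(\tr(a\OO))=1\}.
\]
A lattice is a compact open $\OO$-submodule. For a lattice $L\subset V$ put $L^\vee=\{x:(x,L)\subseteq I_V\}$, and call $L$ \emph{unimodular} if $L=L^\vee$. Call $L$ \emph{even} if $L\subseteq L^\vee$ and each $(x,x)$, $x\in L$, has the form $a+\epsilon\bar a$ with $a\in I_V$. It is enough to check the last condition on generators. Using a basis, one sees that $L$ is even if and only if $(x,y)=B(x,y)+\epsilon\overline{B(y,x)}$ for a sesquilinear $B$ with $B(L,L)\subseteq I_V$. Lengths are taken over $\OO_F$. The same definitions apply to $W$, with $I_W$ and $-\epsilon$. The setting is symmetric in $V$ and $W$ until a good lattice is chosen.

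\section{\bf The Heisenberg group and the Weil representation}

The space $S$ has an inner product and carries unitary operators $\U(w)$, $w\in\WW$, which act smoothly and irreducibly and satisfy
\[
\U(w)\U(w')=\psi(\tfrac12\la w,w'\ra)\U(w+w'),\qquad \omega(g)\U(w)\omega(g)^{-1}=\U(gw).
\]
For a compact open subgroup $A\subset\WW$ let $A^\perp=\{w:\psi(\la w,A\ra)=1\}$. For lattices $L\subset V$ and $\Lambda\subset W$ we have $(L\otimes\Lambda)^\perp=L^\vee\otimes\Lambda^\vee$. We use the following standard form of the Stone--von Neumann theorem. If scalar multiples of the $\U(a)$ form a smooth representation of $A$, then its fixed space has dimension $[A^\perp:A]^{1/2}$ and is irreducible under $\U(A^\perp)$.

Let $\Lambda\subset W$ be any even lattice. Write $(\lambda,\mu)=B(\lambda,\mu)-\epsilon\overline{B(\mu,\lambda)}$ with $B(\Lambda,\Lambda)\subseteq I_W$, and put
\[
\beta(x\otimes\lambda,y\otimes\mu)=\tr\big((x,y)\overline{B(\lambda,\mu)}\big),\qquad \U_\beta(w)=\psi(\tfrac12\beta(w,w))\U(w).
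\]
Then $\beta(w,w')-\beta(w',w)=\la w,w'\ra$, so
\begin{equation}\label{E:beta}
\U_\beta(w)\U_\beta(w')=\psi(-\beta(w',w))\U_\beta(w+w').
\end{equation}
This is the Heisenberg group in Weil's form, which is also the one used in \cite{T}.

\begin{Lem}\label{L:canonical}
If $L\subset V$ is even, then $\U_\beta$ is a homomorphism on $L\otimes\Lambda$. This homomorphism does not depend on $B$, and it does not change when the roles of $V$ and $W$ are exchanged.
\end{Lem}
\begin{proof}
The first claim follows from \eqref{E:beta}, since $\psi\circ\beta=1$ on $L\otimes\Lambda$. For the others it suffices to consider $w=x\otimes\lambda$. Write $(x,x)=a+\epsilon\bar a$ and $(\lambda,\lambda)=b-\epsilon\bar b$ with $a\in I_V$ and $b\in I_W$. Then
\[
\tfrac12\tr\big((x,x)\bar b\big)-\tfrac12\tr\big(a\overline{(\lambda,\lambda)}\big)=\epsilon\tr(ab)\in\ker\psi .
\]
The first term does not involve $a$, and the second does not involve $b$.
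\end{proof}

Let $S_{L,\Lambda}$ be the fixed space of this homomorphism. By the lemma, $(g,h)\in G\times H$ maps $S_{L,\Lambda}$ onto $S_{gL,h\Lambda}$. When $\Lambda$ is fixed we write $S_L$ for this space and $P_L$ for the orthogonal projection onto it. We have $S_{L'}\subseteq S_L$ if $L\subseteq L'$, and $S=\bigcup_LS_L$.

Let $\FF\cong S\otimes\overline S$ be the span of the operators $v\mapsto(v,v_1)v_2$ with $v_1,v_2\in S$. The Weyl transform $f\mapsto\int f(w)\U(w)\,dw$ is a bijection $C_c^\infty(\WW)\to\FF$; in a Schr\"odinger model it is a partial Fourier transform. We call $f$ the symbol of the operator. Conjugation by $\omega(h)$ corresponds to the linear action of $h$ on symbols.

Let $V^\square=V\oplus V^-$, where $V^-$ is $V$ with the negated form. Then $\FF$ is the Heisenberg representation for $V^\square\otimes W$. Its operators $\U_\beta$ are
\[
(w_1,w_2)\cdot T=\U_\beta(w_1)\,T\,\U_\beta(w_2)^{-1},
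\]
and they satisfy \eqref{E:beta} with $\beta$ formed from $V^\square$. Put $u=w_1-w_2$ and $s=\frac12(w_1+w_2)$. We have $\U(w_1)\U(w)\U(w_2)^{-1}=\psi(\la s,w\ra+\frac12\la s,u\ra)\U(w+u)$, and therefore on symbols
\begin{equation}\label{E:symbol}
((w_1,w_2)\cdot f)(w)=\psi\big(\la s,w\ra+\beta(u,s)\big)f(w-u).
\end{equation}

For an even lattice $N\subset V^\square$, let $\FF_N$ be the space fixed by $N\otimes\Lambda$. By Lemma \ref{L:canonical} for $V^\square$, it is stable under conjugation by the stabilizer of $\Lambda$ in $H$. Also
\[
\omega(g)\FF_N=\FF_{(g,1)N}\quad(g\in G),\qquad \FF_{L_1\oplus L_2}=P_{L_1}\FF P_{L_2}.
\]

\section{\bf On lattices}

We rely on the following form of Witt's theorem.

\begin{Thm}[{\cite[\S1, result (1)]{F}}]\label{T:Witt}
Every isometry between direct summands of an even unimodular lattice extends to an isometry of the lattice.
\end{Thm}

The theorem in \cite{F} is stated for unimodular quadratic spaces over a semiperfect ring, with any form parameter and with no assumption on $2$. The ring $\OO$ is semiperfect. After dividing the form by a generator of $I_V$ and conjugating the involution accordingly, even forms are exactly the quadratic spaces for the maximal form parameter. Note that the intersection of a lattice with a $D$-submodule is a direct summand.

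For an even lattice $L\subset V$ put
\[
M_L=\{(x,y)\in L^\vee\oplus L^\vee:x-y\in L\}\subset V^\square .
\]
It is the sum of $L\oplus0$ and the totally isotropic diagonal copy of $L^\vee$, and it is even and unimodular. The lattice $(g,1)M_L$ meets the two summands of $V^\square$ in $gL$ and $L$. It equals $M_L$ exactly when $g\in J(L)$.

\begin{Lem}\label{L:glue}
Every even unimodular lattice $M\subset V^\square$ has the form $(g,1)M_L$ with $g\in G$ and $L$ even.
\end{Lem}
\begin{proof}
Let $x_1,\dots,x_m$ be a basis of the intersection of $M$ with the diagonal, and let $\gamma$ generate $I_V$. Choose $y_j\in M$ with $(y_j,x_i)=\gamma\delta_{ij}$. Let $B$ be a sesquilinear form exhibiting $M$ as even, and replace $y_j$ by $y_j-\sum_ix_i\gamma^{-1}B(y_i,y_j)$. The $y_j$ now span a totally isotropic submodule. Hence $M$ is hyperbolic, and all even unimodular lattices in $V^\square$ are isometric.

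Put $L=\{y:(0,y)\in M\}$ and choose an isometry $M_L\to M$. The submodule $0\oplus L$ is a direct summand of both lattices. By Theorem \ref{T:Witt} we may take the isometry to be the identity on it. It then has the form $(g,1)$.
\end{proof}

\begin{Lem}\label{L:neighbor}
If $M\subset V^\square$ is even unimodular and $N\subset V^\square$ is even, then $(M\cap N^\vee)+N$ is even unimodular. If $L_0\subset V$ is a maximal even lattice, every even lattice is conjugate to a sublattice of $L_0$. In particular there are finitely many $G$-orbits of even lattices with given $d(L)$.
\end{Lem}
\begin{proof}
The two summands are even and pair into $I_V$, so the sum is even. Its dual is $(M+N)\cap N^\vee=(M\cap N^\vee)+N$. Now take $N=L\oplus L_0$. By Lemma \ref{L:glue}, $N\subseteq(g,1)M_{L'}$ for some $g$ and $L'$. Then $L'=L_0$ and $L\subseteq gL_0$. The index of $L$ in $gL_0$ is determined by $d(L)$.
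\end{proof}

\begin{Lem}\label{L:WittJ}
Let $\Lambda\subset W$ be even, and let $\phi:Y\to Y'$ be a bijective isometry between $D$-submodules of $W$. Suppose that $\phi(Y\cap\Lambda^\vee)=Y'\cap\Lambda^\vee$ and that $\phi(\lambda)-\lambda\in\Lambda$ for $\lambda\in Y\cap\Lambda^\vee$. Then $\phi$ extends to an element of $J(\Lambda)$.
\end{Lem}
\begin{proof}
The isometry $\phi\oplus1$ maps $M_\Lambda\cap(Y\oplus W^-)$ onto $M_\Lambda\cap(Y'\oplus W^-)$. By Theorem \ref{T:Witt} it extends to an isometry of $M_\Lambda$. This extension is the identity on $W^-$, so it is $(h,1)$ with $h\in J(\Lambda)$.
\end{proof}

\begin{Def}\label{D:good}
An even lattice $\Lambda\subset W$ with stabilizer $K$ is \emph{good} if it is unimodular, or if all of the following hold: $D=E$; $W$ is Hermitian; $\Delta=\Lambda^\vee/\Lambda$ is a cyclic $\OO$-module; and the $K$-orbits on $\Delta$ are the fibers of the map
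\[
\Delta\to F/\tr(I_W),\qquad\lambda\mapsto(\lambda,\lambda).
\]
\end{Def}

\begin{Lem}\label{L:good}
After exchanging $V$ and $W$ if necessary, $W$ contains a good lattice for a suitable $I_W$.
\end{Lem}
\begin{proof}
We may assume that $W$ is symplectic if $D=F$ and Hermitian otherwise. If $D\ne E$, take $I_W=\OO$. A symplectic or orthonormal basis then spans an even unimodular lattice.

Let $D=E$, with maximal ideal $\p$. Recall that Hermitian spaces are classified by their dimension and their determinant modulo norms.

Suppose $E/F$ is unramified, and take $I_W=\OO$. There is an orthogonal basis $\lambda_0,\lambda_1,\dots$ with $(\lambda_i,\lambda_i)=1$ for $i>0$ and with $(\lambda_0,\lambda_0)$ equal to $1$ or a uniformizer. Its span is even. Either $\Delta=0$, or $\Delta$ is the residue field of $E$ and the map in question is a multiple of the residual norm. Its fibers are the orbits of the norm one elements of $E$ acting on $\lambda_0$.

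Suppose $E/F$ is ramified, with different $\p^\nu$. Then $\tr(\p^j)=\p_F^{\lfloor(j+\nu)/2\rfloor}$, and some unit congruent to $1$ modulo $\p_F^{\nu-1}$ is not a norm \cite[V, \S3]{Se}. Take $I_W=\p^{1-\nu}=\gamma\OO$, so that $\tr(I_W)=\OO_F$. For $b\in\OO_F$, the Gram matrix $\left(\begin{smallmatrix}1&\gamma\\ \bar\gamma&b\end{smallmatrix}\right)$ is even. It is unimodular when $1-b/\Nm\gamma$ is a unit, and this unit can be chosen to be a norm or a non-norm. So every space of even dimension has an even unimodular lattice.

In odd dimension, take the orthogonal sum of such a lattice and $\OO\lambda_0$, where $(\lambda_0,\lambda_0)\in\OO_F^\times$. Then $\Delta\cong\p^{1-\nu}/\OO$. Let $x,z\in\p^{1-\nu}$, with $z$ of valuation $-n<0$. In
\[
\Nm(x+z)-\Nm(x)=\Nm(z)+\tr(\bar xz),
\]
the first term on the right has valuation $-n$ in $F$, and the second has valuation at least $\lfloor(1-n)/2\rfloor>-n$. So the map $\Delta\to F/\OO_F$ is injective. Since it is $K$-invariant, $\Lambda$ is good.
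\end{proof}

\section{\bf Two key lemmas}

The first lemma holds for any two even lattices.

\begin{Lem}[First Key Lemma]\label{L:key1}
Let $L\subset V$ and $\Lambda\subset W$ be even. Then $G\cdot S_{L,\Lambda}$ is a sum of $J(\Lambda)$-isotypic components of $S$, and $H\cdot S_{L,\Lambda}$ is a sum of $J(L)$-isotypic components of $S$.
\end{Lem}

The second describes the commutant of $K$.

\begin{Lem}[Second Key Lemma]\label{L:key2}
Let $\Lambda$ be good and let $N\subset V^\square$ be even. Every element of $\FF_N$ that commutes with $K$ is a linear combination of operators $\omega(g)P_L$, where $g\in G$, $L$ is even, and $N\subseteq(g,1)M_L$.
\end{Lem}

For $N=L_1\oplus L_2$, the last condition says that $gL\supseteq L_1$ and $L\supseteq L_2$.

\section{\bf A proof of the first key lemma}

In this section $\Lambda$ is any even lattice. Let $\mathfrak g=\{c\in\End_D(V):(cx,y)+(x,cy)=0\}$. For $c\in\mathfrak g$, a lattice $X\subset V$, and $w_0\in X\otimes\Lambda^\vee$, put
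\[
f_{c,X,w_0}(w)=\psi(\tfrac12\la cw,w\ra)\,\mathbf 1_{w_0+X\otimes\Lambda}(w).
\]

\begin{Lem}\label{L:SW}
These functions span $C_c^\infty(\WW)^{J(\Lambda)}$.
\end{Lem}
\begin{proof}
They are $J(\Lambda)$-invariant, and they have no common zero. The product of two of them is zero or is another one, with lattice $X\cap X'$. So their span is an algebra. A function in it takes finitely many values, so the algebra contains the characteristic functions of the non-zero level sets of its elements. By compactness, it is therefore enough to show that the functions separate $J(\Lambda)$-orbits.

Suppose that $w$ and $w'$ are not separated. Regard them as linear maps $V^*\to W$, where $V^*=\Hom_D(V,D)$. Taking $X$ large gives $\la cw,w\ra=\la cw',w'\ra$ for all $c\in\mathfrak g$. If $e_i$ is a basis of $V$ and $w=\sum e_i\otimes\lambda_i$, then
\[
\la cw,w\ra=\sum_{i,j}\tr\big((ce_i,e_j)\overline{(\lambda_i,\lambda_j)}\big).
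\]
The matrix $(ce_i,e_j)$ runs over all $(-\epsilon)$-Hermitian matrices, and the trace pairing on these is non-degenerate. Hence $w$ and $w'$ pull the form of $W$ back to the same form on $V^*$.

Let $\xi\in V^*$ satisfy $w(\xi)\in\Lambda^\vee$. Choose a lattice in $V^*$ that contains $\xi$ and is mapped into $\Lambda^\vee$ by $w$, and let $X\subset V$ be its $\OO$-dual. Then $w\in X\otimes\Lambda^\vee$. The function $f_{0,X,w}$ shows that $w'\in w+X\otimes\Lambda$, so $w'(\xi)-w(\xi)\in\Lambda$. The same holds with $w$ and $w'$ exchanged.

In particular $\ker w=\ker w'$, since $\ker w=\{\xi:w(F\xi)\subseteq\Lambda^\vee\}$. So $w(\xi)\mapsto w'(\xi)$ is a well-defined isometry that satisfies the hypotheses of Lemma \ref{L:WittJ}. That lemma gives $w'\in J(\Lambda)w$.
\end{proof}

\begin{Prop}\label{P:span}
Let $N\subset V^\square$ be even. Every $T\in\FF_N$ that commutes with $J(\Lambda)$ lies in $\sum_M\FF_M$, where $M$ runs over the even unimodular lattices containing $N$.
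\end{Prop}
\begin{proof}
Use the coordinates $(s,u)\mapsto(s+\frac u2,s-\frac u2)$ on $V^\square$. In them the form is $(s,u')+(u,s')$. Given $f=f_{c,X,w_0}$, put
\[
M=\{(s,0):s\in X^\vee\}\oplus\{(cu,u):u\in X\}.
\]
The two summands are totally isotropic and dual to each other, so $M$ is even unimodular.

We check with \eqref{E:symbol} that $f\in\FF_M$. An element $s\in X^\vee\otimes\Lambda$ multiplies $f$ by $\psi(\la s,w\ra)$, which is $1$ on $X\otimes\Lambda^\vee$. For $u\in X\otimes\Lambda$ we have
\[
f(w-u)=\psi(-\la cu,w\ra+\tfrac12\la cu,u\ra)f(w).
\]
So $(cu,u)$ multiplies $f$ by the value of $\psi$ at
\[
\beta(u,cu)+\tfrac12\la cu,u\ra=\tfrac12\big(\beta(u,cu)+\beta(cu,u)\big)=0.
\]

By Lemma \ref{L:SW}, we can now write $T=\sum T_i$ with $T_i\in\FF_{M_i}$ and $M_i$ even unimodular. Average this identity over $N\otimes\Lambda$, which fixes $T$. The action of $(M_i\cap N^\vee)\otimes\Lambda$ commutes with the averaging. So the average of $T_i$ lies in $\FF_{M_i'}$, where $M_i'=(M_i\cap N^\vee)+N$. This lattice is even unimodular by Lemma \ref{L:neighbor}.
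\end{proof}

\begin{proof}[Proof of Lemma \ref{L:key1}]
Let $E_1\subseteq S_L$ and $E_2\subseteq S$ be isomorphic irreducible $J(\Lambda)$-subspaces. Let $T$ be the orthogonal projection onto $E_1$ followed by an isomorphism $E_1\to E_2$. Then $T$ commutes with $J(\Lambda)$, and $T\in\FF_{L_1\oplus L}$ for a small enough $L_1$.

By Proposition \ref{P:span} and Lemma \ref{L:glue}, $T$ is a sum of elements of spaces $\FF_{(g,1)M_{L'}}$ with $L'\supseteq L$. Such an element has image in $S_{gL'}=\omega(g)S_{L'}\subseteq\omega(g)S_L$. Hence $E_2\subseteq G\cdot S_L$, which is the first assertion. The second follows by exchanging $V$ and $W$, as Lemma \ref{L:canonical} allows.
\end{proof}

\section{\bf A proof of the second key lemma}

From now on $\Lambda$ is good.

\begin{Prop}\label{P:diag}
For even $L$, the $K$-invariants in $\FF_{M_L}$ are spanned by the operators $\omega(j)P_L$ with $j\in J(L)$.
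\end{Prop}
\begin{proof}
Put $M=M_L$. The projection $P_L$ commutes with $K$ and with $\U(L^\vee\otimes\Lambda^\vee)$, and it lies in $\FF_{L\oplus L}$. So $P_L$, and hence each $\omega(j)P_L$, is a $K$-invariant element of $\FF_M$. If $\Lambda$ is unimodular, then $\FF_M$ is a line and we are done. Assume therefore that $D=E$, $\epsilon=-1$, and $\Delta$ is cyclic.

\emph{Step 1: Lagrangians.} Let $X\subset M$ be a totally isotropic direct summand of rank $m$. The form $\beta$ vanishes on $X\otimes W$. The groups $X\otimes\Lambda^\vee$ and $M\otimes\Lambda$ thus act on $\FF$ by commuting homomorphisms, which agree on the intersection. Their sum is self-dual, so their common fixed space is a line $\C\delta_X$. This line is $K$-stable. For $X_0=\{(x,x):x\in L^\vee\}$ we can take $\delta_{X_0}=P_L$.

Call $X$ \emph{regular} if the second projection $X\to L^\vee$ is bijective. In that case $X$ is the graph of an isometry $j$ with $(j-1)L^\vee\subseteq L$. So $X=(j,1)X_0$, and $\delta_X$ is a multiple of $\omega(j)P_L$ with $j\in J(L)$. It suffices to show that the $\delta_X$ with $X$ regular span $\FF_M^K$.

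\emph{Step 2: reduction to a plane.} The space $\FF_M$ is irreducible under $M\otimes\Lambda^\vee$, and $M=X_0\oplus(L\oplus0)$. So $\FF_M$ is spanned by the vectors $(w,0)\cdot P_L$ with $w\in L\otimes\Lambda^\vee$. As $\Delta$ is cyclic, we may take $w=l\otimes\lambda$ with $l\in L$ primitive.

For such an $l$ put $X_l=\{(x,x)\in X_0:(x,l)=0\}$, and let $\EE_l\subseteq\FF_M$ be the subspace fixed by $X_l\otimes\Lambda^\vee$. It is $K$-stable, has dimension $|\Delta|$, and contains $(l\otimes\lambda,0)\cdot P_L$. Hence $\FF_M^K=\sum_l\EE_l^K$, and we may fix $l$.

Choose $x_0\in L^\vee$ such that $(x_0,l)$ generates $I_V$. The plane
\[
\Pi=(x_0,x_0)\OO\oplus(l,0)\OO\subset M
\]
is even, unimodular and orthogonal to $X_l$. A primitive isotropic vector $z=(x_0,x_0)a+(l,0)b$ of $\Pi$ gives a summand $X(z)=z\OO\oplus X_l$ as in Step 1, with $\delta_{X(z)}\in\EE_l$. It is regular exactly when $a$ is a unit.

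Choose a primitive isotropic $z_\infty\in\Pi$, with $X(z_\infty)$ not regular if this is possible. Complete it to a basis $z_\infty,z_0$ of isotropic vectors, as in the proof of Lemma \ref{L:glue}. Then $\gamma=(z_\infty,z_0)$ generates $I_V$. For $s\in F\cap I_V$ put
\[
z_s=z_0+z_\infty t,\qquad\text{where }\bar t\gamma=s .
\]
This vector is isotropic and forms a basis with $z_\infty$. Two vectors with non-unit coefficient $a$ cannot form a basis, so $X(z_s)$ is regular.

\emph{Step 3: Gaussians.} Put $\delta=\delta_{X(z_\infty)}$ and $e_\lambda=(z_0\otimes\lambda)\cdot\delta$ for $\lambda\in\Delta$. These are eigenvectors of $z_\infty\otimes\Lambda^\vee$ with distinct characters, so they form a basis of $\EE_l$. By \eqref{E:beta}, and because $\beta(z_\infty t\otimes\lambda,z_0\otimes\lambda)=s(\lambda,\lambda)$,
\[
f_s:=\sum_{\lambda\in\Delta}(z_s\otimes\lambda)\cdot\delta=\sum_{\lambda\in\Delta}\psi\big(s(\lambda,\lambda)\big)e_\lambda .
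\]
This vector is non-zero and is fixed by $z_s\otimes\Lambda^\vee$. So it is a multiple of $\delta_{X(z_s)}$, and in particular it is $K$-invariant.

The group $K$ acts on $\delta$ by a character $\chi$, and $k\in K$ sends $e_\lambda$ to $\chi(k)e_{k\lambda}$. The invariance of $f_0$ gives $\chi=1$. Thus $\EE_l^K$ is the space of $K$-invariant functions on $\Delta$. Since $\Lambda$ is good, these are the functions of $(\lambda,\lambda)$ modulo $\tr(I_W)$. The maps $y\mapsto\psi(sy)$ with $s\in F\cap I_V$ are all the characters of $F/\tr(I_W)$. Hence the $f_s$ span $\EE_l^K$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:key2}]
By Proposition \ref{P:span}, the operator is a sum of elements of spaces $\FF_M$ with $M\supseteq N$ even unimodular. Averaging over $K$ makes each summand $K$-invariant. By Lemma \ref{L:glue}, $M=(g,1)M_L$, so $\FF_M^K=\omega(g)\FF_{M_L}^K$. Now apply Proposition \ref{P:diag}, noting that $(gj,1)M_L=M$ for $j\in J(L)$.
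\end{proof}

\section{\bf A proof of the main theorem}

We begin with the types. Write $S^\tau=\Hom_K(\tau,S)$ and $S^\tau_L=\Hom_K(\tau,S_L)$. Call $L$ \emph{$\tau$-maximal} if it is maximal among even lattices with $S_L^\tau\neq0$. Every even $L$ with $S_L^\tau\ne0$ lies in a $\tau$-maximal lattice.

\begin{proof}[Proof of Theorem \ref{T:types}]
Let $L$ be $\tau$-maximal, let $0\neq x\in S_L^\tau$, and let $y\in S_{L_1}^\tau$ for some even $L_1$. Let $T$ be the orthogonal projection onto $x(\tau)$ followed by $yx^{-1}$. Then $T$ is a $K$-invariant element of $\FF_{L_1\oplus L}$, and $Tx=y$. Expand $T$ by Lemma \ref{L:key2}. Since $P_{L'}x=0$ for $L'\supsetneq L$, we get
\begin{equation}\label{E:cyclic}
y=\sum_ic_i\,\omega(g_i)x\qquad\text{with }g_iL\supseteq L_1 .
\end{equation}
So $x$ generates $S^\tau$. If $L_1$ is $\tau$-maximal and $y\neq0$, then $g_iL=L_1$, because $S^\tau_{g_iL}\neq0$. So the $\tau$-maximal lattices form one orbit. For $L_1=L$ the $g_i$ lie in $G_L$, so $S_L^\tau$ is irreducible.

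Finally, let $L$ be maximal for both $\tau$ and $\tau'\not\cong\tau$. By Lemma \ref{L:key2}, the projection onto $x(\tau)$ acts on $S_L^\tau\oplus S_L^{\tau'}$ as an element of $\C[G_L]$. This element is non-zero on the first summand and zero on the second. So the two representations of $G_L$ are not isomorphic.
\end{proof}

It follows that $\deg\tau$ is the least $d(L)$ with $S_L^\tau\ne0$.

\begin{Lem}\label{L:adm}
If $\pi$ is admissible, then $\dim\Hom_K(\tau,\Theta(\pi))\le\dim\Hom_{G_{L_\tau}}(\rho_\tau,\pi)$ for all $\tau\in\TT$. In both directions, $\Theta$ preserves admissibility.
\end{Lem}
\begin{proof}
The dual of $\Hom_K(\tau,\Theta(\pi))$ is $\Hom_G(S^\tau,\pi)$, and $\rho_\tau$ generates $S^\tau$. This gives the inequality, and with it the admissibility of $\Theta(\pi)$.

Let $\sigma$ be an admissible representation of $H$. Fix $0\neq v\in S$, and let $C\subset G$ be any compact open subgroup fixing $v$. For small $L$ we have $v\in S_L$, and $J(L)$ is the product of $J(L)\cap C$ and the kernel of the cover. Then $S^{J(L)\cap C}$ is a $J(L)$-isotypic component that contains $v$. By Lemma \ref{L:key1}, $S^C\subseteq H\cdot S_L$. So $\Theta(\sigma)^C$ is a quotient of $(S_L\otimes\sigma^\vee)_K$, which is finite dimensional.
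\end{proof}

Fix $d$, and put
\[
Y=S\Big/\sum_{d(L)<d}GH\cdot S_L .
\]
By Lemma \ref{L:key1} and Theorem \ref{T:types}, $Y$ has conductor $\geq d$ for both $G$ and $H$. Conversely, since $G$ and $H$ commute, any $G$-map or $H$-map from $S$ to a representation of conductor $\geq d$ factors through $Y$.

The set $\TT_d=\{\tau\in\TT:\deg\tau=d\}$ is finite by Lemma \ref{L:neighbor}. Using compact induction, put
\[
\cP=\bigoplus_{\tau\in\TT_d}\ind_{G_{L_\tau}}^G\rho_\tau,\qquad \cQ=\bigoplus_{\tau\in\TT_d}\ind_K^H\tau,
\]
and let $\cA=\End_G(\cP)$ and $\cB=\End_H(\cQ)$. The representations $\cP$ and $\cQ$ are finitely generated and projective. The functors $\pi^\flat=\Hom_G(\cP,\pi)$ and $\sigma^\flat=\Hom_H(\cQ,\sigma)$ are therefore exact and commute with direct sums. Their values are right modules over $\cA$ and $\cB$.

Write $Y^\cQ=\Hom_H(\cQ,Y)$, a representation of $G$, and $Y^\cP=\Hom_G(\cP,Y)$, a representation of $H$. Put
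\[
Z=\Hom_{G\times H}(\cP\boxtimes\cQ,Y)=\Hom_G(\cP,Y^\cQ)=\Hom_H(\cQ,Y^\cP).
\]
Let $z\in Z$ be the sum over $\tau\in\TT_d$ of the maps induced by the inclusions $\rho_\tau\boxtimes\tau\subseteq S$.

\begin{Prop}\label{P:cyclic}
\begin{enumerate}
\item The maps $z:\cP\to Y^\cQ$ and $z:\cQ\to Y^\cP$ are surjective, and $Z=z\cA=z\cB$.
\item Let $\pi$ be a subquotient of a direct sum of copies of $Y$, for $G$ or for $H$. Then $c(\pi)>d$ if and only if $\pi^\flat=0$.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $d(L)=d$. If $\tau$ occurs in $S_L$ and $L$ is not $\tau$-maximal, then $\deg\tau<d$, so $\tau$ does not occur in $Y$. Hence the image $Y_L$ of $S_L$ in $Y$ is a quotient of
\begin{equation}\label{E:new}
\bigoplus_{\tau:\ L\text{ is }\tau\text{-maximal}}S_L^\tau\boxtimes\tau .
\end{equation}
By Theorem \ref{T:types}, the $S_L^\tau$ in this sum are irreducible and pairwise non-isomorphic. Let $\rho$ be an irreducible representation of $G_L$ that has a $J(L)$-type in common with $S_L$. Lemma \ref{L:key1} gives $S[\rho]\subseteq H\cdot S_L$, and so
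\begin{equation}\label{E:gen}
Y[\rho]=H\cdot Y_L[\rho].
\end{equation}

(1) The first map is surjective by Theorem \ref{T:types}. For $L=L_\tau$ and $\rho=\rho_\tau$, \eqref{E:new} shows that $Y_L[\rho]$ is the image of $\rho_\tau\boxtimes\tau$. So the second map is surjective by \eqref{E:gen}. Since $\cP$ and $\cQ$ are projective, every element of $Z$ factors through $z$ on either side.

(2) For $H$ this is the definition. For $G$, $\pi^\flat\neq0$ clearly implies $c(\pi)\le d$. Conversely, if $c(\pi)=d$, then $\pi$ contains some $\rho$ as above. This $\rho$ occurs in $Y$, hence in $Y_L$ by \eqref{E:gen}. By \eqref{E:new}, $(L,\rho)$ is conjugate to some $(L_\tau,\rho_\tau)$ with $\tau\in\TT_d$. So $\pi^\flat\neq0$.
\end{proof}

The actions of $\cA$ and $\cB$ on $Z$ commute. So the annihilator of $z$ in either algebra is the annihilator of $Z$, a two-sided ideal. Put
\[
R_d=\cA/\Ann_\cA(z).
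\]
The rule $za=zb$ defines an anti-isomorphism between $R_d$ and $\cB/\Ann_\cB(z)$. Through it we regard right modules over the latter as left $R_d$-modules. Thus $Z\cong R_d$ as a bimodule, and the two Hecke algebras act on $Z$ as mutual commutants.

\begin{proof}[Proof of Theorem \ref{T:main}]
We argue for $G$. The argument for $H$ is the same, since it uses only the symmetric statements above. By Proposition \ref{P:cyclic}(2), the objects of $\Pure_d(G)$ are the quotients of sums of copies of $Y$ that have no non-zero subrepresentation or quotient killed by $\flat$.

(1) The space $Y^\cP$ is the image of $z:\cQ\to Y^\cP$, so it is killed by $\Ann_\cA(z)$. Hence $\pi^\flat$ is an $R_d$-module for every $\pi\in\Pure_d(G)$.

Let $(\phi_i)_{i\in I}$ generate $\pi^\flat$. The map $\phi=(\phi_i):\cP^{(I)}\to\pi$ is surjective, because its cokernel is killed by $\flat$. This shows that $\flat$ is faithful. Given a module map $\alpha:\pi^\flat\to\pi'^\flat$, let $\phi'=(\alpha\phi_i):\cP^{(I)}\to\pi'$. Every relation $\sum\phi_ia_i=0$ is also satisfied by the $\alpha\phi_i$. So $\phi'(\ker\phi)$ is killed by $\flat$, and it vanishes by purity. Therefore $\phi'$ descends to a map $\pi\to\pi'$ inducing $\alpha$, and $\flat$ is full.

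Every right $R_d$-module has the form $Z^{(I)}/Z'$, where $Z^{(I)}=((Y^\cQ)^{(I)})^\flat$. Divide $(Y^\cQ)^{(I)}$ by the sum of the images of the maps in $Z'$. Since $\cP$ is finitely generated and projective, $\flat$ sends this sum to $Z'$. Then divide by the largest subrepresentation killed by $\flat$. The result is generated by images of $\cP$ and is a quotient of a sum of copies of $Y$. So it is an object of $\Pure_d(G)$ with the given module.

(2) Let $\pi\in\Pure_d(G)$ be admissible. Since $\Hom_G(S,\pi)=\Hom_G(Y,\pi)$, we have $\Theta(\pi)=(Y\otimes\pi^\vee)_G$. The dual of $\Theta(\pi)^\flat$ is therefore $\Hom_G(Y^\cQ,\pi)$. We claim that
\begin{equation}\label{E:dual}
\Hom_G(Y^\cQ,\pi)\longrightarrow\pi^\flat,\qquad\eta\mapsto\eta\circ z,
\end{equation}
is bijective. It is injective because $z:\cP\to Y^\cQ$ is surjective. For $\phi\in\pi^\flat$ we have
\[
\phi(\ker z)^\flat=\phi\cdot\Ann_\cA(z)=0 .
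\]
So $\phi(\ker z)=0$ by purity, and $\phi$ factors through $z$. This proves the claim. If $za=zb$, then \eqref{E:dual} carries the action of $b$ to that of $a$. As $\pi^\flat$ is finite dimensional, $\Theta(\pi)^\flat$ is its dual module.

Next we show that $\Theta(\pi)$ is generated by images of $\cQ$. The $\rho_\tau^\vee$-isotypic components of $\pi^\vee$, for $\tau\in\TT_d$, generate $\pi^\vee$. Indeed, the annihilator in $\pi$ of the subrepresentation they generate is killed by $\flat$. So $\Theta(\pi)$ is spanned by the images of the spaces $Y[\rho_\tau]\otimes\pi^\vee$. By Proposition \ref{P:cyclic}(1), each $Y[\rho_\tau]$ is generated under $H$ by images of $\cQ$, as required.

Now $\Theta(\pi)$ is a quotient of a sum of copies of $Y$, and it is admissible by Lemma \ref{L:adm}. Hence $\theta(\pi)$ is an admissible object of $\Pure_d(H)$, and $\theta(\pi)^\flat=\Theta(\pi)^\flat$. All these constructions are functorial in $\pi$. Finally, $\theta(\theta(\pi))^\flat$ is the double dual of $\pi^\flat$, so $\theta\circ\theta\cong{\rm id}$ by (1).
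\end{proof}

\begin{proof}[Proof of Theorem \ref{T:irred}]
A non-zero $G$-map $S\to\pi$ is non-zero on some $S_L$. So $d$ is finite and $\pi\in\Pure_d(G)$. The module $\pi^\flat$ is non-zero. It is simple, because $\pi$ is irreducible and $\cP$ is projective. Hence its dual $\Theta(\pi)^\flat$ is simple.

We have seen that $\Theta(\pi)$ is generated by images of $\cQ$. So $\flat$ sends any proper subrepresentation of $\Theta(\pi)$ to a proper submodule, that is, to $0$. The kernel of $\Theta(\pi)\to\theta(\pi)$ therefore contains every proper subrepresentation. This proves (1).

The inequalities in (2) follow from Lemma \ref{L:adm}. The equalities hold because the bijection \eqref{E:dual} is a direct sum over $\tau\in\TT_d$. Part (3) follows from the same argument for $H$ together with Theorem \ref{T:main}.
\end{proof}

\section{\bf Unramified dual pairs}

Suppose that $L_1\subset V$ and $\Lambda\subset W$ are both even and unimodular, and put $A=L_1\otimes\Lambda$. Then $S_{L_1}$ is a line $\C s_0$. The vectors $s_w=\U(w)s_0$, for $w$ in a set of representatives of $\WW/A$, form an orthogonal basis of eigenvectors of $A$. For $L\subseteq L_1$ we have $P_Ls_w=s_w$ if $w\in L^\vee\otimes\Lambda$, and $P_Ls_w=0$ otherwise.

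In this section we identify the linear stabilizers of $L_1$ and $\Lambda$ with their lifts fixing $s_0$. (If $s_0$ is an eigenvector for a character of order greater than $2$, these lifts are taken after extending the cover by scalars.) For $L\subseteq L_1$ put
\[
\Gamma(L)=\{g\in G_{L_1}:(g-1)L_1\subseteq L\}.
\]
For $w\in L^\vee\otimes\Lambda$, this group fixes $w+A$, so it acts on $s_w$ by a character $\psi^w$. Let $\ell(\pi)$ be the least length of $L_1/L$ such that $\pi^{J(L)}\neq0$. Define $\ell(\sigma)$ in the same way from the sublattices of $\Lambda$.

\begin{Thm}\label{T:unram}
Let $L\subseteq L_1$ be a lattice. The following statements hold, and so do those with $V$ and $W$ exchanged.
\begin{enumerate}
\item $S^{J(L)}=H\cdot S_L$.
\item Let $w,w'\in L^\vee\otimes\Lambda$, and suppose that neither lies in $L'^\vee\otimes\Lambda$ for any $L\subsetneq L'\subseteq L_1$. If $\psi^w=\psi^{w'}$ on $\Gamma(L)$, then $w'\in Kw+A$.
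\item If $\pi$ is irreducible admissible and $\Theta(\pi)\ne0$, then $\ell(\theta(\pi))=\ell(\pi)=c(\pi)/2$.
\end{enumerate}
\end{Thm}
\begin{proof}
(1) The space $\FF_{M_L}$ is a line, and it contains $\omega(j)P_L$ for $j\in J(L)$. So $J(L)$ acts on $S_L$ by a character. This character is trivial because $s_0\in S_L$. Now apply Lemma \ref{L:key1}.

(2) Let $T$ be the orthogonal projection onto the span of the $s_{kw}$, $k\in K$. It commutes with $K$ and with $\U(A)$, and $T=P_LTP_L$. So $T\in\FF_N^K$ for the even lattice
\[
N=\{(x,x):x\in L_1\}+(L\oplus L).
\]
By Lemma \ref{L:key2}, $T$ is a combination of operators $\omega(g)P_{L'}$ with $N\subseteq(g,1)M_{L'}$. This inclusion gives $L\subseteq L'\subseteq L_1$ and $(g^{-1}-1)L_1\subseteq L'$. The terms with $L'\neq L$ kill $s_w$ and $s_{w'}$. In the other terms $g\in\Gamma(L)$. So $T$ acts on $s_w$ and $s_{w'}$ by the same scalar. Hence $Ts_{w'}=s_{w'}$, which means that $w'\in Kw+A$.

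(3) Lemma \ref{L:neighbor} gives $c(\pi)=2\ell(\pi)$. Put $\sigma=\theta(\pi)$, and let $\Lambda'\subseteq\Lambda$ satisfy $\sigma^{J(\Lambda')}\neq0$. By (1) with $V$ and $W$ exchanged, the surjection $S\to\pi\boxtimes\sigma$ is non-zero on some $s_w$ with $w\in L_1\otimes\Lambda'^\vee$. Put
\[
L=\{x\in L_1:\psi(\la x\otimes\Lambda,w\ra)=1\}.
\]
Then $s_w\in S_L$, so $\pi^{J(L)}\neq0$. Moreover $L_1/L$ embeds in the character group of $\Lambda/\Lambda'$. Thus $\ell(\pi)\leq\ell(\sigma)$, and equality holds by symmetry.
\end{proof}

We close with the comparison to \cite{T}. The self-dual lattices used there are even for symplectic spaces, for split even dimensional quadratic spaces, and for the unramified unitary spaces. Take a pair of these, with a polarization of Type 1 or Type 2 in the sense of \cite[\S5]{T}. The form $\beta$ of that paper is then of the kind used in Section 2. By Lemma \ref{L:canonical}, its lattice model is the one above and its spaces $S_L$ are ours. Its groups $J_1(L)^\circ$ and $H_1(L)$ are our $J(L)$ and $\Gamma(L)$.

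Parts (1) and (2) of Theorem \ref{T:unram} are therefore the first and second conjectural lemmas of \cite[\S6]{T} for these pairs, for all sublattices and in every residue characteristic. In the second lemma, the conjugating element is taken in the opposite member of the pair, as in the special cases proved in \cite[\S8]{T}.

\begin{thebibliography}{MVW}

\bibitem[F]{F} U. A. First, {\it Witt's extension theorem for quadratic spaces over semiperfect rings}, J. Pure Appl. Algebra 219 (2015); arXiv:1408.0522.

\bibitem[GS]{GS} W. T. Gan and B. Sun, {\it The Howe duality conjecture: quaternionic case}, in Representation theory, number theory, and invariant theory, Progr. Math. 323 (2017), 175--192.

\bibitem[GT]{GT} W. T. Gan and S. Takeda, {\it A proof of the Howe duality conjecture}, J. Amer. Math. Soc. 29 (2016), 473--493.

\bibitem[GW]{GW} Z. Geng and K. Wu, {\it Multiplicity one property for archimedean theta correspondence}, arXiv:2609.26630.

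\bibitem[GNW]{GNW} D. Gross, S. Nezami and M. Walter, {\it Schur--Weyl duality for the Clifford group with applications}, Comm. Math. Phys. 385 (2021), 1325--1393.

\bibitem[H1]{H79} R. Howe, {\it $\theta$-series and invariant theory}, Proc. Sympos. Pure Math. 33, Part 1 (1979), 275--285.

\bibitem[H2]{H89} R. Howe, {\it Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989), 535--552.

\bibitem[H3]{H90} R. Howe, {\it Another look at the local $\theta$-correspondence for an unramified dual pair}, Israel Math. Conf. Proc. 2 (1990), 93--124.

\bibitem[MS]{MS} B. Mesland and M. H. \c{S}eng\"un, {\it Equal rank local theta correspondence as a strong Morita equivalence}, Selecta Math. 30 (2024).

\bibitem[Mi]{Mi} A. M\'inguez, {\it Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008), 717--741.

\bibitem[MVW]{MVW} C. M{\oe}glin, M.-F. Vign\'eras and J.-L. Waldspurger, {\it Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.

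\bibitem[MG]{MG} F. Montealegre-Mora and D. Gross, {\it Rank-deficient representations in the theta correspondence over finite fields arise from quantum codes}, arXiv:1906.07230.

\bibitem[NRS]{NRS} G. Nebe, E. M. Rains and N. J. A. Sloane, {\it Self-dual codes and invariant theory}, Springer, 2006.

\bibitem[N]{N} V. V. Nikulin, {\it Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980), 103--167.

\bibitem[Se]{Se} J.-P. Serre, {\it Local fields}, Graduate Texts in Math. 67, Springer, 1979.

\bibitem[T]{T} S. Takeda, {\it On the lattice model of the Weil representation and the Howe duality conjecture}, arXiv:1206.3589.

\bibitem[Wa]{Wa} J.-L. Waldspurger, {\it D\'emonstration d'une conjecture de dualit\'e de Howe dans le cas $p$-adique, $p\neq2$}, Israel Math. Conf. Proc. 2 (1990), 267--324.

\end{thebibliography}
\end{document}
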